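\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\D{\mathcal{D}}
\def\h{\mathcal{H}}
\def\sli{\mathcal{P}}
\def\ii{\mathbf{i}}
\def\kk{\mathbf{k}}
\def\DQ{\D_\infty(Q)}
\def\GL{\widetilde{\mathrm{GL}}{}^+_2(\RR)}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\ToSt}{ToSt}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\Hom}{Hom}
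\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rep}{rep}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\Stap{\Stab^\circ}

\title[Stein model for spaces of stability conditions]
{Stein model for spaces of stability conditions and a flow of total stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that each connected component of the space of stability conditions on any triangulated category is a Stein manifold, and that the global dimension function is plurisubharmonic. If the Grothendieck group has rank $n\ge2$, each component is a homotopy retract of a complex of dimension $n-2$. Thus it is contractible in rank two and homotopy equivalent to a graph in rank three. We also settle Qiu's conjecture on the critical points of the global dimension function of a Dynkin quiver. It holds on the space of total stability conditions, which we show to be contractible, and it fails outside that space in every type containing $D_5$.

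\vskip .3cm
{\parindent=0pt \it Key words: stability condition, Stein manifold, contractibility, global dimension function, total stability condition, Gepner point}
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The stability conditions on a triangulated category form a complex manifold, with the central charge as a local coordinate \cite{B07}. The global shape of this manifold has been determined for many individual categories, but little is known about it in general.

For a Dynkin quiver, Qiu-Zhang \cite{QZ22} describe the total stability conditions by convex polygons, and Chang-Qiu-Zhang \cite{CQZ} read the hearts off these polygons to prove Reineke's conjecture. These works grow out of a programme that seeks the homotopy type of stability spaces through Morse theory for the global dimension function. In this paper, we show that stability spaces and this function are always convex in the sense of complex analysis. We deduce a bound on the homotopy dimension of stability spaces, and we then decide the Morse-theoretic conjecture for Dynkin quivers.

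\subsection{Topology of spaces of stability conditions}
Let $\D$ be a triangulated category. Fix a quotient $\Lambda\cong\ZZ^n$ of its Grothendieck group and a connected component $\Stap$ of the corresponding space $\Stab\D$. It has real dimension $2n$.

A folklore conjecture predicted that $\Stap$ is contractible. This is true, for instance, for curves \cite{Mac}, Kronecker quivers \cite{DK} and Dynkin quivers \cite{QW}. It is also true for the principal components of $\PP^2$ \cite{L17} and of K3 surfaces of Picard rank one \cite{BB}. However, Chen-Huang-Qiu-Yu \cite{CHQY1,CHQY2} have found stability spaces that are not even aspherical. So one asks which part of the conjecture holds for all categories. The closest general result that we know is Li's real reduction \cite{L25}, which maps $\Stap$ with convex fibres onto a possibly non-Hausdorff manifold of real dimension $n$.

\subsection{Qiu's conjecture and total stability}
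The global dimension of a stability condition $\sigma=(Z,\sli)$ is defined in \cite{IQ,Q18} as
\[
  \gldim\sigma=\sup\{\phi_2-\phi_1\mid \Hom(\sli(\phi_1),\sli(\phi_2))\ne0\}.
\]
Let $Q$ be a Dynkin quiver with Coxeter number $h$, and $\DQ=\D^b(\kk Q)$. A stability condition on $\DQ$ is \emph{total} if all indecomposable objects are stable. By \cite[Prop.~3.5]{Q18}, the space $\ToSt(Q)$ of these is the set $\{\gldim<1\}$. It contains the Gepner point $\sigma_G$ of \cite{KST}, where $\gldim$ takes its least value $1-2/h$. Qiu's conjecture (\cite{Q18,Q20}, see also \cite[\S~1]{QZ22}) reads as follows.

\begin{conjecture}\label{conj}
On $\Stab\DQ/\CC$, the function $\gldim$ behaves as a piecewise Morse function with $\sigma_G$ as its only critical point, so that the space can be contracted by lowering $\gldim$.
\end{conjecture}

Qiu-Zhang divide the conjecture into a part outside $\ToSt(Q)$ and a part inside it. The first is proved for type $A$ in \cite{Q20}. The second is left open in \cite{QZ22} even for type $A$, where it asks for a canonical deformation of convex polygons to regular ones along which $\gldim$ decreases. For recent results on the infimum of $\gldim$ in other categories, see \cite{WZ}.

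\subsection{Stein model and the flow to the Gepner point}
Our first result needs no assumption on $\D$.

\begin{theorem}[Proposition~\ref{pp:psh} and Theorem~\ref{thm:Stein}]\label{thm:A}
The manifolds $\Stap$ and $\Stap/\CC$ are Stein. On them, $\gldim$ is either plurisubharmonic or identically $+\infty$.
\end{theorem}

Hence $\Stap$ has the homotopy type of a complex of dimension $n-1$. Our main theorem removes one more dimension by using the hearts of finite length.

\begin{theorem}[Theorem~\ref{thm:model}]\label{thm:B}
Let $n\ge2$. Suppose that $K\D$ has rank $n$ or, more generally, that condition $(\star)$ of \S~\ref{sec:flat} holds. Then $\Stap/\CC$ contains a Stein hypersurface $\Sigma$ with an open subset $\Sigma^\circ$ whose inclusion into $\Stap/\CC$ is a homotopy equivalence. Consequently:
\begin{itemize}
\item $\Stap$ is a homotopy retract of a CW complex of dimension at most $n-2$;
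\item if $n=2$, then $\Stap$ is contractible;
\item if $n=3$, then $\Stap$ is homotopy equivalent to a graph.
\end{itemize}
\end{theorem}

The theorem applies to every component, not only to a principal one. It covers bounded derived categories of finite-dimensional algebras, and numerical stability conditions on smooth complex projective varieties (Remark~\ref{rem:star}). The examples in Appendix~\ref{app} show that the bound $n-2$ is optimal under $(\star)$, and that $n-1$ is optimal without it. In those examples $\Lambda$ is a proper quotient of the numerical Grothendieck group.

For Dynkin quivers we obtain the following answer to Conjecture~\ref{conj}.

\begin{theorem}[Theorem~\ref{thm:Qiu}]\label{thm:C}
For every Dynkin quiver $Q$, the only critical point of $\gldim$ on $\ToSt(Q)/\CC$ is $\sigma_G$. An explicit flow contracts $\ToSt(Q)/\CC$ to $\sigma_G$ and strictly lowers $\gldim$ away from $\sigma_G$. In particular, $\ToSt(Q)$ is contractible.

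In types $D_n$ $(n\ge5)$, $E_6$, $E_7$ and $E_8$, the function $\gldim$ also has local minima of value $1$. So the part of Conjecture~\ref{conj} outside $\ToSt(Q)$ is false.
\end{theorem}

\begin{remark}
As far as we know, the expectation that stability spaces are Stein is due to Kontsevich; we are not aware of a published proof. In \S~\ref{sec:model} we measure hearts by the spread of the phases of a fixed object. This device is used in \cite{BB}, and a similar analysis of extreme cohomology objects appears in \cite{BT}. The decomposition of two-dimensional stability spaces into orbits and hearts is studied in \cite{BPPW}. In type $A$, our flow is a relative of the classical smoothing of polygons by finite Fourier series \cite{Sch}. The local minima rest on a phenomenon discovered by Marczinzik \cite{Mar} and Diaz-Gilbert-Kinser \cite{DGK}: a total stability function with prescribed real part need not exist.
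\end{remark}

\section{Preliminaries}
This section collects the facts that we need about stability conditions and Stein manifolds.

\subsubsection*{Conventions}
We fix a surjection $v\colon K\D\to\Lambda\cong\ZZ^n$ with $n\ge1$, and a Euclidean norm on $\Lambda_\RR$. Write $\|E\|=\|v(E)\|$. The space $V=\Hom(\Lambda,\CC)$ has the dual Hermitian norm. All stability conditions $\sigma=(Z,\sli)$ have $Z\in V$ and satisfy the support property, i.e.
\begin{equation}\label{eq:rho}
  \rho(\sigma):=\sup\{\log\|E\|-\log|Z(E)| \;:\; E\text{ is $\sigma$-semistable}\}<\infty .
\end{equation}
The heart of $\sigma$ is $\sli[0,1)$. For $E\ne0$, we denote by $\phi^+(E)$ and $\phi^-(E)$ the largest and smallest phases of its Harder-Narasimhan factors $A_i$. Its mass is $m(E)=\sum|Z(A_i)|$.

By \eqref{eq:rho}, the semistable objects of bounded mass have only finitely many classes in $\Lambda$. So the masses of nonzero objects have a positive lower bound, and every $E\neq0$ is an iterated extension of finitely many \emph{stable factors}, whose masses add up to $m(E)$.

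The topology of $\Stab\D$ is given by the generalized metric
\[
 d(\sigma,\sigma')=\sup_{E\ne0}\max\Big\{|\phi^+_\sigma(E)-\phi^+_{\sigma'}(E)|,\;
 |\phi^-_\sigma(E)-\phi^-_{\sigma'}(E)|,\;\Big|\log\frac{m_\sigma(E)}{m_{\sigma'}(E)}\Big|\Big\},
\]
and $\sigma\mapsto Z$ is a local homeomorphism to $V$ \cite{B07}. The group $\GL$ and its subgroup $\CC$ act on $\Stap$. Put
\[
  X=\Stap/\CC .
\]
The central charge induces a local biholomorphism $p\colon X\to\PP(V)$. For any object $G\ne0$, the functions $\phi^-(G)$ and $\log m(G)$ give a homeomorphism $\Stap\cong X\times\CC$.

\begin{theorem}\cite[Thm.~1.2]{Ba}\label{thm:Bayer}
Let $q$ be a quadratic form on $\Lambda_\RR$ which is nonnegative on the classes of $\sigma$-semistable objects. Let $Z_t$ be a path in $V$ starting at $Z_\sigma$, such that $q$ is negative definite on every $\ker Z_t\subset\Lambda_\RR$. Then $Z_t$ lifts to a path in $\Stab\D$ starting at $\sigma$.
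\end{theorem}

The next lemma is well known.

\begin{lemma}\label{lem:open}
A $\sigma$-stable object $E$ is stable on a neighbourhood of $\sigma$.
\end{lemma}
\begin{proof}
Let $\phi$ be the phase of $E$. Suppose that $\sigma_k\to\sigma$ and that $E$ is not $\sigma_k$-stable. Splitting off the first $\sigma_k$-stable factor gives a triangle $A_k\to E\to B_k\to A_k[1]$ with $A_k,B_k\ne0$. With respect to $\sigma_k$, both objects have mass at most $m(E)$ and phases between $\phi^-(E)$ and $\phi^+(E)$. So their $\sigma$-semistable factors have bounded masses, and phases tending to $\phi$. Only finitely many classes occur among these factors. Hence $A_k,B_k\in\sli_\sigma(\phi)$ for large $k$, which contradicts the stability of $E$.
\end{proof}

A \emph{Riemann domain} over a complex manifold $M$ is a connected Hausdorff manifold $Y$ with a local biholomorphism $Y\to M$. For $M=\CC^k$, let $r(y)$ be the supremum of the radii of the balls, centred at the image of $y$, over which there is a continuous section through $y$. Such a section exists as soon as all radii of the ball lift to paths starting at $y$. We abbreviate plurisubharmonic to \emph{psh}.

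\begin{theorem}\label{thm:SCV}\leavevmode
\begin{itemize}
\item[(a)] \cite{Oka} A Riemann domain over $\CC^k$ is Stein if and only if $-\log r$ is psh or $r\equiv\infty$.
\item[(b)] \cite{Fu,Ta} Let $p\colon Y\to\PP^k$ be a Riemann domain. Suppose that $\PP^k$ is covered by open sets with Stein preimages. Then $Y$ is Stein or $p$ is an isomorphism.
\item[(c)] \cite{AF} A Stein manifold of complex dimension $k$ has the homotopy type of a CW complex of dimension at most $k$.
\end{itemize}
\end{theorem}

\section{Plurisubharmonic functions}
In this section, we prove Theorem~\ref{thm:A}.

\subsection{Support constant and global dimension}
A continuous function $u$ is psh if each point has a neighbourhood with a pluriharmonic function that is at most $u$ and agrees with $u$ at that point. Indeed, the sub-mean value inequality then holds on all small circles. The suprema defining $\rho$ and $\gldim$ need not be attained, so we apply this test after penalizing large masses.

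\begin{proposition}\label{pp:psh}
The function $\rho$ is continuous and psh on $\Stap$. So is $\gldim$, unless it is identically $+\infty$.
\end{proposition}
\begin{proof}
For $\epsilon\ge0$, set
\begin{align*}
 \rho_\epsilon(\sigma)&=\sup_{E\ne0}\big(\log\|E\|-(1+\epsilon)\log m(E)\big),\\
 g_\epsilon(\sigma)&=\sup_{\Hom(E,F)\ne0}\big(\phi^-(F)-\phi^+(E)-\epsilon\log m(E)-\epsilon\log m(F)\big).
\end{align*}
Both suprema may be restricted to stable objects. For the first, the stable factors $E_i$ of $E$ satisfy $\|E\|\le\sum\|E_i\|$ and $m(E)=\sum m(E_i)$. So some $E_i$ has $\|E_i\|/m(E_i)\ge\|E\|/m(E)$, as well as $m(E_i)\le m(E)$. For the second, $\Hom(E,F)\ne0$ implies $\Hom(E_i,F_j)\ne0$ for some stable factors, and the term of $(E_i,F_j)$ is at least that of $(E,F)$. In particular $\rho_0=\rho$ and $g_0=\gldim$.

The index sets above do not depend on $\sigma$, and each term is $(2+2\epsilon)$-Lipschitz for $d$. So $\gldim$ is finite everywhere on $\Stap$ or nowhere; in what follows about $g_\epsilon$ we assume the former. Since masses are bounded below, $\rho_\epsilon$ and $g_\epsilon$ are finite and continuous.

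Fix $\sigma$ and $\epsilon>0$, and consider the terms given by stable objects. They are at most $\rho(\sigma)-\epsilon\log m(E)$ and $\gldim\sigma-\epsilon\log(m(E)m(F))$, respectively. So the terms above any given bound involve objects of bounded mass, and hence finitely many classes. Moreover, $\phi(F)-\phi(E)$ lies in $[0,\gldim\sigma]$ and is determined modulo $2$ by the classes. Thus both suprema are attained by stable objects.

These objects stay stable near $\sigma$ by Lemma~\ref{lem:open}. There $\log m$ and $\pi\phi$ are the real and imaginary parts of a branch of $\log Z$. So the maximizing terms are pluriharmonic near $\sigma$, and $\rho_\epsilon$ and $g_\epsilon$ are psh.

Finally, on a ball of finite radius for $d$, all masses are at least some $\mu>0$. As $\epsilon$ decreases to $0$, the psh functions $\rho_\epsilon+\epsilon\log\mu$ and $g_\epsilon+2\epsilon\log\mu$ increase to $\rho$ and $\gldim$ on this ball. The limits are continuous, hence psh.
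\end{proof}

\subsection{The Stein property}
Let $r$ be the boundary distance of the Riemann domain $\Stap\to V$. It is finite, since $Z\neq0$, and continuous.

\begin{lemma}\label{lem:r}
We have $r\ge e^{-\rho}$.
\end{lemma}
\begin{proof}
The form $q(\gamma)=e^{2\rho(\sigma)}|Z(\gamma)|^2-\|\gamma\|^2$ is nonnegative on $\sigma$-semistable classes. Suppose that $\|Z'-Z\|<e^{-\rho(\sigma)}$ and $0\ne\gamma\in\ker Z'$. Then $|Z(\gamma)|<e^{-\rho(\sigma)}\|\gamma\|$, so $q(\gamma)<0$. Now apply Theorem~\ref{thm:Bayer}.
\end{proof}

\begin{theorem}\label{thm:Stein}
The manifolds $\Stap$ and $X$ are Stein, and $\Stap$ is biholomorphic to $X\times\CC$.
\end{theorem}
\begin{proof}
We show that $-\log r$ is psh by the usual sliding of discs. Let $f$ be a holomorphic map from a neighbourhood of the disc $|t|\le1$ to $\Stap$. Let $P$ be a polynomial with
\begin{equation}\label{eq:disc}
  r(f(t))\ge|e^{-P(t)}|
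\end{equation}
for $|t|=1$. It suffices to prove \eqref{eq:disc} for $|t|\le1$.

Fix $W\in V$ with $\|W\|<1$. Let $\lambda\mapsto F(t,\lambda)$ be the lift, starting at $f(t)$, of the path
\[
  Z_{f(t)}+\lambda e^{-P(t)}W,\qquad 0\le\lambda\le1,
\]
as far as it exists. For $|t|=1$ it exists on all of $[0,1]$. These lifts fill a compact set, on which $\rho\le C$ for some $C$. Suppose that $F$ exists for all $|t|\le1$ and $\lambda\le\lambda_0$. Then $F(-,\lambda_0)$ is a holomorphic disc. By Proposition~\ref{pp:psh} and the maximum principle, $\rho\le C$ on it. By Lemma~\ref{lem:r}, $r\ge e^{-C}$ on it. So $F$ extends past $\lambda_0$ by an amount that does not depend on $\lambda_0$, and hence it exists up to $\lambda=1$. As $W$ was arbitrary, \eqref{eq:disc} follows. By Theorem~\ref{thm:SCV}(a), $\Stap$ is Stein.

If $n=1$, then $X$ is a point, so let $n\ge2$. For $0\ne\gamma\in\Lambda$, regard $A_\gamma=\{Z\in V\mid Z(\gamma)=1\}$ as an affine chart of $\PP(V)$. The stability conditions in $\Stap$ with $Z(\gamma)=1$ form a closed submanifold, which is Stein. It is a covering space of $p^{-1}(A_\gamma)$, and passing to a covering space does not change the boundary distance over $A_\gamma$. So $p^{-1}(A_\gamma)$ is Stein by Theorem~\ref{thm:SCV}(a).

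By Theorem~\ref{thm:SCV}(b), either $X$ is Stein or $p$ is an isomorphism. In the latter case $\Stap\to V\setminus\{0\}$ would be a connected covering with infinite deck group generated by $[2]$. This is impossible, because $V\setminus\{0\}$ is simply connected. Finally, the principal $\CC$-bundle $\Stap\to X$ is holomorphically trivial since $H^1(X,\mathcal O_X)=0$.
\end{proof}

In particular, each sublevel set $\{\gldim<c\}$ in $\Stap$ or in $X$ is Stein.

\section{Stein model via hearts}\label{sec:model}
In this section, we assume $n\ge2$ and prove Theorem~\ref{thm:B}. We attach a half-space in $X$ to each heart of finite length, and show that these half-spaces can be removed without changing the homotopy type.

\subsection{Flat stability conditions}\label{sec:flat}
\begin{definition}
A stability condition is \emph{flat} if $\Re Z$ and $\Im Z$ are linearly dependent over $\RR$.
\end{definition}

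Up to the $\CC$-action, a flat stability condition has real central charge. Then all phases are integers, and its heart $\sli(0)$ has finite length. We consider the following condition.
\begin{itemize}
\item[$(\star)$] For each $\sigma\in\Stap$ with real central charge, the heart of $\sigma$ has exactly $n$ simple objects up to isomorphism.
\end{itemize}
The classes of these simples then form a basis of $\Lambda$.

\begin{remark}\label{rem:star}
The simples of a heart of finite length form a basis of $K\D$. So $(\star)$ holds if $K\D$ has rank $n$. It also holds if $\D$ has no heart of finite length.

It holds as well for the numerical Grothendieck group of a smooth complex projective variety. Indeed, the derived category has a split generator, so a heart of finite length has finitely many simples. If such a heart exists, the rational Chow groups are therefore finite-dimensional. Then the motive is a sum of Lefschetz motives \cite{Ki}, and $K\D$ has the same rank as its numerical quotient.
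\end{remark}

Extend the inner product of $\Hom(\Lambda,\RR)$ to a complex bilinear form on $V$. For $Z=x+\ii y$ we have $(Z,Z)=\|x\|^2-\|y\|^2+2\ii(x,y)$. Define
\[
  \Sigma=p^{-1}\{[Z]\in\PP(V)\mid (Z,Z)=0\}\subset X .
\]
It is a smooth closed hypersurface. By Theorem~\ref{thm:Stein}, it is a Stein manifold of dimension $n-2$, possibly disconnected.

\begin{lemma}\label{lem:quadric}
Let $U\subset X$ be an open set without flat points, whose preimage in $\Stap$ is $\GL$-invariant. Then the inclusion $U\cap\Sigma\to U$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
For $\sigma$ over $U$ with $Z=x+\ii y$, let $\Gamma$ be the Gram matrix of $(x,y)$, rescaled to have determinant $1$. The path $\Gamma^{-t/2}$, $0\le t\le1$, lifts to a path in $\GL$ starting at the identity. Let it act on $\sigma$, so that $(x,y)$ is multiplied by $\Gamma^{-t/2}$. At $t=1$ the Gram matrix is scalar, i.e. $(Z,Z)=0$. This is a deformation retraction of the preimage of $U$ onto that of $U\cap\Sigma$. The lemma follows since $\Stap\cong X\times\CC$.
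\end{proof}

\subsection{Half-spaces attached to hearts}
Assume $(\star)$, and assume that $\Stap$ contains a stability condition with real central charge. Let $\h_0$ be its heart and $G$ the direct sum of the $n$ simples of $\h_0$. From now on we represent each point of $X$ by the unique $\sigma$ with
\[
  \phi^-_\sigma(G)=0,\qquad m_\sigma(G)=1 .
\]
Let $\mathfrak F$ be the set of hearts of flat points in this normalization. For $\h\in\mathfrak F$, the cohomology objects $H^i_\h(G)$ vanish for $i>0$, and $H^0_\h(G)\ne0$. The \emph{level} $a(\h)\ge0$ is the largest $a$ with $H^{-a}_\h(G)\ne0$. For each $\h\in\mathfrak F$ we choose a simple quotient $S_\h$ of $H^0_\h(G)$.

Assign to the simples of $\h$ arbitrary positive masses, and phases that differ pairwise by less than $1$. There is a unique stability condition for which the simples are stable with these masses and phases, cf. \cite[Prop.~5.3]{B07}. Such stability conditions form an open subset of $\Stap$. On its image in $X$, the $n-1$ functions $\log\big(Z(S)/Z(S_\h)\big)$, for simples $S\not\cong S_\h$, are coordinates.

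\begin{definition}
The \emph{half-space} $B_\h\subset X$ consists of those stability conditions as above for which $S_\h$ has phase $0$ and all other simples of $\h$ have a common phase $\psi\in[0,1)$.
\end{definition}

Such a $\sigma$ has heart $\h$, and $\h=\sli[0,\psi]$. It does satisfy $\phi^-(G)=0$, because $G\in\sli[0,\infty)$ and $\Hom(G,S_\h)\ne0$. So the half-spaces are pairwise disjoint. In the coordinates above, after a real linear change, we have
\begin{equation}\label{eq:half}
  B_\h=\RR^{n-1}\times[0,1)\times\{0\}\subset\RR^{n-1}\times\RR\times\RR^{n-2}.
\end{equation}
Every flat point of $X$ lies in some $B_\h$, with $\psi=0$.

\begin{lemma}\label{lem:G}
Let $\sigma\in B_\h$ have parameter $\psi$.
\begin{itemize}
\item[(a)] If $0\le\phi^+(E)<\psi$, then $\Hom(G,E)\ne0$.
\item[(b)] We have $\phi^+(G)=a(\h)+\psi$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Take the triangle $E'\to E\to E''\to E'[1]$ with $0\ne E'\in\sli[0,\psi)$ and $E''\in\sli(-\infty,0)$. A simple subobject of $E'$ in $\h$ has phase less than $\psi$, so it is $S_\h$. The composite
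\[
  G\to H^0_\h(G)\twoheadrightarrow S_\h\hookrightarrow E'
\]
is nonzero. It stays nonzero as a map to $E$, because $\Hom(G,E''[-1])=0$.

(b) Put $a=a(\h)$. Then $\phi^+(G)=a+\phi^+(H^{-a}_\h(G))\le a+\psi$. So it suffices to find a simple subobject of $H^{-a}_\h(G)$ other than $S_\h$. If $a>0$, then
\[
  \Hom\big(H^0_\h(G),H^{-a}_\h(G)\big)=\Hom(G,G[-a])=0,
\]
since $G$ lies in the heart $\h_0$. So $S_\h$ is not a subobject of $H^{-a}_\h(G)$, and any simple subobject will do. If $a=0$, then $\h_0\subset\h$ and hence $\h_0=\h$. In this case all $n\ge2$ simples are subobjects of $G$.
\end{proof}

\begin{lemma}\label{lem:locfin}
The family $(B_\h)_{\h\in\mathfrak F}$ is locally finite in $X$.
\end{lemma}
\begin{proof}
Let $\sigma\in B_\h$ and $\sigma'\in B_{\h'}$ have slicings $\sli,\sli'$ and parameters $\psi,\psi'$. Suppose that $d(\sigma,\sigma')<1/4$.

If $\psi,\psi'<1/2$, then $\h\subset\sli'(-1/4,3/4)$ and $\sli'(-1/2,0)=0$. So $\h\subset\h'$, and hence $\h=\h'$.

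If $\psi,\psi'\ge1/2$, take $0\ne E\in\sli'(-\infty,0)$. Then $\Hom(G,E)=0$ and $\phi^+_\sigma(E)<1/4<\psi$. Lemma~\ref{lem:G}(a) gives $E\in\sli(-\infty,0)$. By symmetry $\sli(-\infty,0)=\sli'(-\infty,0)$, and again $\h=\h'$.

So a set of diameter less than $1/4$ meets at most two half-spaces.
\end{proof}

\begin{lemma}\label{lem:closure}
Every point of $\overline{B_\h}\setminus B_\h$ lies in some $B_{\h'}$ with $a(\h')=a(\h)+1$.
\end{lemma}
\begin{proof}
Let $\sigma_k\in B_\h$ converge to $\sigma$. By Lemma~\ref{lem:G}(b), their parameters converge to $\psi=\phi^+_\sigma(G)-a(\h)\in[0,1]$. By continuity of $\phi^\pm$, the object $S_\h$ is $\sigma$-semistable of phase $0$, and the other simples of $\h$ are $\sigma$-semistable of phase $\psi$.

If $\psi<1$, then $\h\subset\sli[0,1)$. So $\h$ is the heart of $\sigma$, and $\sigma\in B_\h$. If $\psi=1$, then $Z$ is real on a basis of $\Lambda$. So $\sigma$ is flat, and its heart has level $\phi^+_\sigma(G)=a(\h)+1$.
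\end{proof}

\subsection{Removing the half-spaces}
\begin{proposition}\label{pp:remove}
The set $X_0=X\setminus\bigcup_{\h\in\mathfrak F}B_\h$ is open, and its inclusion into $X$ is a homotopy equivalence.
\end{proposition}
\begin{proof}
Let $X_a$ be the complement of the half-spaces of level at least $a$. For a finite set $J$ of hearts of level $a$, put $X_{a,J}=X_a\cup\bigcup_{\h\in J}B_\h$. The complement of $X_{a,J}$ is a locally finite union of half-spaces by Lemma~\ref{lem:locfin}, and it contains their closures by Lemma~\ref{lem:closure}. So $X_{a,J}$ is open.

Let $\h\notin J$ have level $a$, and write $U=X_{a,J}$ and $U'=X_{a,J\cup\{\h\}}$. In the coordinates \eqref{eq:half}, the open set $U'$ contains a neighbourhood of $B_\h$ of the form
\[
  N=\{(x,\psi,u)\mid -\epsilon(x)<\psi<1,\ |u|<\epsilon'(x,\psi)\},
\]
with $\epsilon$ and $\epsilon'$ positive and continuous. The set $N$ is contractible. So is $N\setminus B_\h$, which is homeomorphic to the product of $\RR^{n-1}$ with the complement of a closed ray in $\RR^{n-1}$. We have $U'=U\cup N$ and $U\cap N=N\setminus B_\h$. So $U\to U'$ is a homotopy pushout of the homotopy equivalence $U\cap N\to N$, and it is itself a homotopy equivalence.

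Hence each inclusion $X_a\to X_{a,J}$ is a homotopy equivalence. Every compact subset of $X_{a+1}$ lies in some $X_{a,J}$, so $X_a\to X_{a+1}$ is a weak equivalence. Every compact subset of $X$ lies in some $X_a$, so $X_0\to X$ is a weak equivalence. Whitehead's theorem completes the proof.
\end{proof}

\begin{theorem}\label{thm:model}
Suppose that $n\ge2$ and that $(\star)$ holds. Then there is an open subset $\Sigma^\circ\subset\Sigma$ such that the inclusion $\Sigma^\circ\to X$ is a homotopy equivalence. Moreover:
\begin{itemize}
\item[(a)] $\Stap$ is a homotopy retract of a CW complex of dimension at most $n-2$. In particular, its homology and cohomology with any local coefficients vanish in degrees above $n-2$.
\item[(b)] If $n=2$, then $\Stap$ is biholomorphic to $\CC^2$ or to the product of $\CC$ and a disc.
\item[(c)] If $n=3$, then $\Stap$ is homotopy equivalent to a graph.
\end{itemize}
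\end{theorem}
\begin{proof}
If $X$ has no flat point, put $X_0=X$. Otherwise let $X_0$ be as in Proposition~\ref{pp:remove}. The flat locus in $\Stap$ is $\GL$-invariant. So is the preimage of the part $\psi>0$ of each $B_\h$. Indeed, this preimage consists of those $\sigma$ for which $S_\h$ is stable of some phase $\alpha$, and the other simples of $\h$ are stable of a common phase in $(\alpha,\alpha+1)$. So Lemma~\ref{lem:quadric} applies to $X_0$, and we can take $\Sigma^\circ=X_0\cap\Sigma$.

The homotopy equivalence $\Sigma^\circ\to X$ factors through $\Sigma$. So $X$ is a homotopy retract of $\Sigma$, and (a) follows from Theorem~\ref{thm:SCV}(c).

If $n=2$, then $\Sigma^\circ$ is discrete, and it is a point because $X$ is connected. So $X$ is a contractible Riemann surface, and (b) follows from uniformization and Theorem~\ref{thm:Stein}. If $n=3$, then $\Sigma^\circ$ is a connected noncompact surface, which gives (c).
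\end{proof}

\begin{remark}
For $n\ge5$, part (a) and Wall's theorem \cite[Thm.~E]{Wa} show that $\Stap$ is homotopy equivalent to a CW complex of dimension at most $n-2$. For every $n\ge2$, part (a) shows that $\Stap$ is contractible if and only if it is $(n-2)$-connected.
\end{remark}

\section{Qiu's conjecture}
In this section, $Q$ is a Dynkin quiver with $n\ge2$ vertices (type $A_1$ is trivial), and $\Lambda=K\DQ$. Put $T=\tau^{-1}$ and $\zeta=e^{2\pi\ii/h}$. We use the following standard facts, cf. \cite{Ha}.
\begin{itemize}
\item The classes of the indecomposable objects are the roots.
\item The AR quiver is $\ZZ Q$. Every non-invertible map between indecomposables is a sum of composites of irreducible maps.
\item The space $\Hom(E,F)$ is dual to $\Hom(F,\tau E[1])$, and $T^hE\cong E[2]$.
\item The eigenvalues of $T$ on $\Lambda_\CC$ lie in $\{\zeta^k\mid1\le k\le h-1\}$, and $\zeta$ has multiplicity one.
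\end{itemize}

\subsection{Critical points among total stability conditions}
Given phases $\phi(E)$ of the indecomposables, we write
\[
  \delta_E=\phi(TE)-\phi(E),\qquad \delta=\min_E\delta_E .
\]
We call $E$ \emph{active} if $\delta_E=\delta$. The next lemma is essentially contained in \cite{Q18,QZ22}.

\begin{lemma}\label{lem:total}
If $\sigma\in\ToSt(Q)$, then $\gldim\sigma=1-\delta$, and every arrow $E\to F$ of the AR quiver satisfies
\begin{equation}\label{eq:arrow}
  \phi(E)<\phi(F)<\phi(TE)<\phi(E)+1 .
\end{equation}
Conversely, let $Z\in V$ and $\phi\colon\Ind\DQ\to\RR$ satisfy $Z(E)\in\RR_{>0}e^{\ii\pi\phi(E)}$ and $\phi(E[1])=\phi(E)+1$. If $\phi$ is weakly increasing along arrows and $\delta>0$, then these data define a total stability condition.
\end{lemma}
\begin{proof}
A nonzero non-invertible map between stable objects strictly increases the phase. Applied to $E\to F\to TE\to E[1]$, this gives \eqref{eq:arrow}. If $\Hom(E,F)\ne0$ for indecomposables $E,F$, then $\phi(F)\le\phi(\tau E)+1$ by Serre duality. Equality holds for $F=\tau E[1]$. Hence $\gldim\sigma=1-\delta$.

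For the converse, let $\sli(\psi)$ consist of the direct sums of indecomposables of phase $\psi$. This is a slicing, in which all Harder-Narasimhan filtrations split. Suppose that $\Ext^1(A,B)\ne0$ for indecomposables $A,B\in\sli(\psi)$. Then $\Hom(B,\tau A)\ne0$, which is impossible because $\phi(\tau A)<\psi$. So $\sli(\psi)$ is semisimple, and its indecomposables are stable.
\end{proof}

By \eqref{eq:arrow}, a total stability condition is determined by $Z$ up to $[2]$. So we regard $\ToSt(Q)/[2]$ as an open subset of $V$, and $\ToSt(Q)/\CC$ as an open subset of $\PP(V)$. The Gepner point $\sigma_G\in\ToSt(Q)/\CC$ is the line $\{Z\mid Z\circ T=\zeta Z\}$, see \cite{KST}. We also have
\begin{equation}\label{eq:sum}
  \sum_{j=0}^{h-1}\delta_{T^jE}=2,\qquad\text{and hence}\quad 0<\delta\le 2/h .
\end{equation}

On $\ToSt(Q)$, the function $\gldim$ is the maximum of the finitely many pluriharmonic functions $1-\delta_E$. As usual for such a maximum, a point is \emph{critical} if there is no tangent vector along which $\delta_E$ has positive derivative for all active $E$. We use the tangent vectors
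\[
  W_k=e^{-\ii\pi k\delta}\,Z\circ T^k,\qquad k\ge1 .
\]
The derivative of $\pi\phi(E)$ along $W_k$ is
\begin{equation}\label{eq:der}
  \Im\frac{W_k(E)}{Z(E)}=\frac{m(T^kE)}{m(E)}\,\sin\Big(\pi\sum_{j=0}^{k-1}(\delta_{T^jE}-\delta)\Big).
\end{equation}

\begin{proposition}\label{pp:crit}
The Gepner point is the only point of $\ToSt(Q)/\CC$ with $\delta=2/h$. It is also the only critical point.
\end{proposition}
\begin{proof}
Suppose that $\delta=2/h$. By \eqref{eq:sum} all objects are active, so each $c_E=W_1(E)/Z(E)$ is a positive real number. An arrow $E\to F$ is an inclusion of indecomposable projectives for some orientation of $Q$. So its cone $C$ is indecomposable, and
\[
  c_C\big(Z(F)-Z(E)\big)=c_FZ(F)-c_EZ(E).
\]
By \eqref{eq:arrow}, $Z(E)$ and $Z(F)$ are independent over $\RR$. Hence $c_E=c_F$. So $c_E$ is a constant $c>0$, and $Z\circ T=c\,\zeta Z$. As $T$ has finite order on $\Lambda$, we get $c=1$ and $\sigma=\sigma_G$. This point is critical because it minimizes $\gldim$.

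Now suppose that $\delta<2/h$. For an active $E$, let $\ell\ge1$ be least such that $T^\ell E$ is not active. By \eqref{eq:sum} it exists and $\ell<h$. Apply \eqref{eq:der} to $E$ and to $TE$. The derivative of $\delta_E$ along $W_k$ is zero for $k<\ell$. For $k=\ell$ it is a positive multiple of $\sin\pi(\delta_{T^\ell E}-\delta)>0$. So for small $\epsilon>0$, every active $\delta_E$ has positive derivative along $\sum_{k=1}^{h-1}\epsilon^kW_k$.
\end{proof}

\subsection{The flow}
\begin{definition}
The \emph{Coxeter flow} on $\ToSt(Q)/[2]\subset V$ is given by
\begin{equation}\label{eq:flow}
  \frac{dZ}{dt}=W_1=e^{-\ii\pi\delta}\,Z\circ\tau^{-1}.
\end{equation}
\end{definition}
The vector field is locally Lipschitz and $\CC^*$-equivariant. Its solutions have the form
\begin{equation}\label{eq:sol}
  Z_t=Z_0\circ\exp(s(t)T),\qquad s(t)=\int_0^te^{-\ii\pi\delta(u)}\,du .
\end{equation}

\begin{lemma}\label{lem:flow}
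The Coxeter flow exists for all $t\ge0$. Along it, $\delta$ is strictly increasing unless $[Z_0]=\sigma_G$.
\end{lemma}
\begin{proof}
By \eqref{eq:der}, an active $E$ has $d\delta_E/dt\ge0$, with equality if and only if $TE$ is active. So the right derivative of $\delta$ is nonnegative, and $\delta$ is nondecreasing.

Suppose that $\delta$ is constant on an interval. Then some $E$ is active on an open subinterval. There $TE$ is active as well, and by induction so is every $T^jE$. By \eqref{eq:sum}, $\delta=2/h$ there. So $[Z_t]=\sigma_G$ by Proposition~\ref{pp:crit}, and $[Z_0]=\sigma_G$ by \eqref{eq:sol}.

Suppose now that the solution exists on $[0,t_0)$ with $t_0<\infty$. Then $\delta$ has a limit $\delta_*\in(0,2/h]$ at $t_0$, and \eqref{eq:sol} defines a limit $Z_{t_0}$. We claim that $Z_{t_0}$ vanishes on no root. It cannot vanish on a whole $T$-orbit, since $\exp(sT)$ is invertible on the span of that orbit. So if the claim fails, there is an $E$ with $Z_{t_0}(E)=0$ and $Z_{t_0}(TE)\ne0$. By \eqref{eq:flow},
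\[
  Z_t(E)=(t-t_0)\,e^{-\ii\pi\delta_*}Z_{t_0}(TE)+o(t_0-t)\qquad\text{as } t\uparrow t_0 .
\]
Hence $e^{\ii\pi\delta_E}$ tends to $-e^{\ii\pi\delta_*}$, which has negative imaginary part. This contradicts $0<\delta_E<1$ and proves the claim.

So the phases, lifted continuously in $t$, have limits at $t_0$. The limits are weakly increasing along arrows and have $\delta=\delta_*>0$. By Lemma~\ref{lem:total}, $Z_{t_0}\in\ToSt(Q)/[2]$, and the solution continues past $t_0$.
\end{proof}

Write $Z=\sum_{k=1}^{h-1}Z^{(k)}$ with $Z^{(k)}\circ T=\zeta^kZ^{(k)}$.

\begin{lemma}\label{lem:Fourier}
If $\sigma\in\ToSt(Q)$, then $Z^{(1)}\ne0$.
\end{lemma}
\begin{proof}
Fix an indecomposable $E$ and put $z_j=Z(T^jE)$ for $j\in\ZZ_h$. These numbers sum to zero, because $1$ is not an eigenvalue of $T$. So $z_j=V_{j+1}-V_j$ for an $h$-gon with vertices $V_j\in\CC$, as in \cite{QZ22}. Its exterior angles $\pi\delta_{T^jE}$ lie in $(0,\pi)$ and add up to $2\pi$. So it is strictly convex and positively oriented.

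Let $A$ and $B$ be the $3\times h$ matrices with columns $(1,V_j,\overline{V_j})$ and $(1,\zeta^j,\zeta^{-j})$, for $0\le j<h$. Each maximal minor of either matrix is $-4\ii$ times the area of a positively oriented triangle. Put $b_\pm=\sum_jV_j\zeta^{\mp j}$. The Cauchy-Binet formula gives
\[
  0<\det(AB^*)=h\big(|b_+|^2-|b_-|^2\big).
\]
Therefore $hZ^{(1)}(E)=\sum_j\zeta^{-j}z_j=(\zeta-1)b_+\ne0$.
\end{proof}

\begin{proposition}\label{pp:conv}
Under the Coxeter flow, $[Z_t]\to\sigma_G$ as $t\to\infty$, locally uniformly in $Z_0$.
\end{proposition}
\begin{proof}
We have $Z_t=\sum_ke^{s(t)\zeta^k}Z_0^{(k)}$ and
\[
  \frac{d}{dt}\Re\big(s(t)\zeta^k\big)=\cos\pi\big(2k/h-\delta(t)\big),\qquad \delta(0)\le\delta(t)\le2/h .
\]
For $2\le k\le h-1$, the number $2k/h-\delta(t)$ lies in $[2/h,\,2-2/h]$. So this derivative is at most $\cos(2\pi/h)$. For $k=1$ it is at least $\cos\pi(2/h-\delta(0))$, which is larger than $\cos(2\pi/h)$. Hence $e^{-s(t)\zeta}Z_t$ converges to $Z_0^{(1)}$ at an exponential rate, locally uniformly in $Z_0$. The limit is nonzero by Lemma~\ref{lem:Fourier}, so it represents $\sigma_G$.
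\end{proof}

\subsection{Local minima in types $D$ and $E$}
\begin{proposition}\label{pp:min}
If the diagram of $Q$ contains $D_5$, then $\gldim$ has a local minimum of value $1$ on $\Stab\DQ$.
\end{proposition}
\begin{proof}
The category $\DQ$ does not depend on the orientation. So we may assume that $Q$ contains the subquiver with arrows
\[
  2\to1,\qquad 3\to2,\qquad 3\to4,\qquad 5\to3 .
\]
Let $\sigma_0$ be the flat stability condition with $\sli(0)=\rep Q$, $Z(S_5)=13$, and $Z(S_i)=1$ for $i\ne5$. Then $\gldim\sigma_0=1$.

Suppose that $\sigma$ is close to $\sigma_0$ and $\gldim\sigma<1$, so that $\sigma$ is total. Write $Z=x+\ii y$ and $Z(S_i)=x_i+\ii y_i$. All representations have phases in $(-1/2,1/2)$. So the slope $y/x$ strictly increases along nonzero non-invertible maps between indecomposable representations. This property is preserved if we add a multiple of $x$ to $y$, or multiply $y$ by a positive number.

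Let $M_I$ be the thin indecomposable representation with support $I$, and put $x_I=x(M_I)$. We may assume that $y_2+y_3=0$. The inclusion $S_2\subset M_{23}$ gives $y_2<0$, so we may assume that $y_2=-1$ and $y_3=1$. The inclusions $S_3\subset M_{35}$, $S_2\subset M_{234}$ and $S_4\subset M_{1234}$ give, respectively,
\[
  y_5>\frac{x_5}{x_3},\qquad y_4>-\frac{x_{234}}{x_2},\qquad y_1+y_4>\frac{x_{1234}}{x_4}\,y_4 .
\]
The representation $M_{12345}$ is the projective of the subquiver at the vertex $5$. So it has a nonzero map to the indecomposable $N$ with dimension vector $(1,2,2,1,1)$. Both have $y=y_1+y_4+y_5$, while $x(N)>x_{12345}$. Hence $y_1+y_4+y_5<0$. Combining the four inequalities, we obtain
\[
  \frac{x_5}{x_3}<\frac{x_{234}\,x_{1234}}{x_2\,x_4}.
\]
At $\sigma_0$ the left side is $13$ and the right side is $12$. So no such $\sigma$ exists near $\sigma_0$.
\end{proof}

\subsection{Summary}
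The results of this section combine as follows.

\begin{theorem}\label{thm:Qiu}
Let $Q$ be a Dynkin quiver.
\begin{itemize}
\item[(a)] The Gepner point is the only critical point of $\gldim$ on $\ToSt(Q)/\CC$. The Coxeter flow gives a deformation retraction of $\ToSt(Q)/\CC$ onto $\sigma_G$, and $\gldim$ strictly decreases along each trajectory other than $\sigma_G$. So $\ToSt(Q)$ and all nonempty sublevel sets of $\gldim$ in it are contractible.
\item[(b)] If $Q$ has type $D_n$ with $n\ge5$, $E_6$, $E_7$ or $E_8$, then $\gldim$ has a local minimum outside $\ToSt(Q)$. So no flow on $\Stab\DQ/\CC$ strictly lowers $\gldim$ everywhere away from $\sigma_G$.
\end{itemize}
\end{theorem}
\begin{proof}
Part (a) follows from Lemmas~\ref{lem:total} and~\ref{lem:flow} and Propositions~\ref{pp:crit} and~\ref{pp:conv}. Part (b) follows from Proposition~\ref{pp:min}.
\end{proof}

The space $\Stab\DQ$ is contractible by \cite{QW}. So the inclusion of $\ToSt(Q)$ is a homotopy equivalence, as Conjecture~\ref{conj} predicts, despite part (b). We do not know whether all sublevel sets $\{\gldim<c\}$ with $c>1$ are contractible.

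\appendix
\section{Examples attaining the bounds}\label{app}
For $N\ge2$, let
\[
  M_N=\{w\in\CC^N\mid e^{w_1}+\dots+e^{w_N}=-1\}.
\]
It is the universal abelian cover of the complement of $N$ affine hyperplanes in general position in $\CC^{N-1}$. By Hattori's theorem \cite{Hat}, this complement is homotopy equivalent to the $(N-1)$-skeleton of the torus $(S^1)^N$. So $M_N$ is homotopy equivalent to the $(N-1)$-skeleton of the cubical tiling of $\RR^N$, i.e. to an infinite wedge of $(N-1)$-spheres.

A stability condition on a direct sum of categories is a choice of one on each summand. A stability condition on $\D^b(\kk)$ is a number $w\in\CC$ with $Z(\kk)=e^w$. Below, $e_i$ denotes the class of $\kk$ in the $i$-th copy of $\D^b(\kk)$.

\begin{example}
Let $n\ge3$, let $C$ be a complex elliptic curve, and put
\[
 \D=\D^b(C)\oplus\D^b(\kk)^{\oplus(n-1)},\qquad
 \Lambda=\big(K_{\mathrm{num}}(C)\oplus\ZZ^{n-1}\big)\big/\ZZ\big([\mathcal O_x]-e_1-\dots-e_{n-1}\big).
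\]
Then $\Lambda$ has rank $n$. The numerical stability conditions on $C$ form a single free $\GL$-orbit, that of $Z=-\deg+\ii\operatorname{rank}$ \cite[\S~9]{B07}. So $\Stab\D$ has no flat points, and $(\star)$ holds. Normalizing the first summand gives a homeomorphism $\Stab\D\cong\GL\times M_{n-1}$. Thus $\Stab\D$ is homotopy equivalent to an infinite wedge of $(n-2)$-spheres.
\end{example}

\begin{example}
Let $n\ge2$, $\D=\D^b(\kk)^{\oplus(n+1)}$ and $\Lambda=\ZZ^{n+1}/\ZZ(e_1+\dots+e_{n+1})$. Then $\Stab\D\cong\CC\times M_n$ is homotopy equivalent to an infinite wedge of $(n-1)$-spheres. So $(\star)$ cannot be dropped from Theorem~\ref{thm:model}.
\end{example}

\end{document}
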